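\documentclass[10pt]{amsart}

\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{rems}[theorem]{Remarks}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
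\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tU}{\widetilde{U}}

\title[Subvarieties of general type without level structure]{Subvarieties of large dimension in locally symmetric varieties are of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a Hodge generic subvariety of an irreducible arithmetic quotient of a bounded symmetric domain is of general type once its dimension exceeds a constant which depends only on the Dynkin type. No level structure is required, and the constant is independent of the field of definition of the group. In a Hilbert modular variety, every subvariety of dimension at least $7$ is of general type. As a consequence, a local system of geometric origin on an open subset of a projective space depends on a number of parameters which is bounded in terms of its rank.
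\end{abstract}

\maketitle

\section{Introduction}

A complex algebraic variety is of general type if the canonical bundle of a smooth projective model is big. When a moduli space has this property, the objects it classifies cannot be written down with free parameters, and Lang's conjectures predict that its entire curves and its rational points are not Zariski dense. One would therefore like to know which subvarieties of a quotient of a bounded symmetric domain are of general type. Nadel \cite{Nadel} confined the entire curves of a suitable finite cover to the boundary, and Brunebarbe established the algebraic counterpart:

\begin{theorem}[Brunebarbe, \cite{Bru}]\label{level}
Every arithmetic lattice $\Gamma$ acting on a bounded symmetric domain $\cD$ has a finite index subgroup $\Gamma'$ for which each subvariety of $\Gamma' \backslash \cD$ is of general type.
\end{theorem}

This theorem has been made effective and extended to variations of Hodge structures \cite{Cad, Bru2}; see also \cite{BT18, Mem} for torsion covers of Hilbert modular varieties. In these works the positivity comes from the level structure. Without it, one knows that the subvarieties are of log general type \cite{Zuo, BC}, after removal of the orbifold locus. This says nothing about their birational class, since every variety has an open subset of log general type.\\

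In this article we study the subvarieties of $\Gamma \backslash \cD$ itself. We show that a large dimension can replace a large level. The dimension required is governed by a single irreducible factor of $\cD$, however many factors there are.

\begin{theorem}[Main result]\label{main}
For every irreducible bounded symmetric domain $\Omega$ there is an integer $N$ with the following property. Let $\cD$ be a bounded symmetric domain having $\Omega$ among its irreducible factors, and let $\Gamma \subset \Aut(\cD)^+$ be an irreducible arithmetic lattice, possibly with torsion. Then every Hodge generic subvariety of $\Gamma \backslash \cD$ of dimension at least $N$ is of general type.
\end{theorem}

A subvariety is Hodge generic if it lies in no proper special subvariety.

\begin{rems}
\begin{enumerate}
\item We prove a more general statement about variations of Hodge structures, see theorem \ref{precise}.
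\item The content of the theorem is its uniformity: $\Gamma$ comes from an absolutely simple group over a totally real field, and $N$ does not depend on the degree of this field.
\item The integer $N$ must depend on $\Omega$, because the hyperelliptic locus in $\mathcal{A}_n$ is Hodge generic and unirational of dimension $2n-1$. Some genericity is also needed, in order to exclude products with a rational factor.
\end{enumerate}
\end{rems}

For Hilbert modular varieties the constant is small and no genericity is needed (cf. section \ref{Hilbert}):

\begin{theorem}\label{main_Hilbert}
Let $F$ be a totally real field of degree $g$ and $\Gamma \subset \mathrm{PGL}_2^+(F)$ a group commensurable with $\mathrm{PSL}_2(\mathcal{O}_F)$. Every subvariety of $\Gamma \backslash \bH^g$ of dimension at least $7$ is of general type.
\end{theorem}

Thus a family of abelian varieties with real multiplication over a unirational base has at most six moduli, whatever their dimension. The closest earlier result is Tsuyumine's theorem \cite{Tsu} that the Hilbert modular variety itself is of general type for $g \geq 7$. Subvarieties of small codimension in $\mathcal{A}_n$ were treated by Weissauer \cite{Wei}, and curves in Hilbert modular varieties by Rousseau and Touzet \cite{RT}.\\

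These results constrain the fundamental groups of all the Zariski open subsets of a variety at once. Call a complex local system \emph{of Hodge origin} if it is a direct summand of the complexification of a polarizable variation of integral Hodge structures ($\bZ$-PVHS). Local systems of geometric origin are of Hodge origin. The rank of the ambient $\bZ$-PVHS grows with the degree of the trace field, and is not bounded in terms of the rank of the summand.

\begin{theorem}\label{main_local_systems}
For every $r \geq 1$ there is an integer $M(r)$ with the following property. Let $U$ be a smooth variety with no dominant rational map to a positive-dimensional variety of general type, for instance an open subset of $\bP^n$. Let $\bV$ be a local system of Hodge origin and of rank $r$ on $U$. Then, after shrinking $U$, there is a morphism $U \to W$ with $\dim W \leq M(r)$ such that $\bV$ has finite monodromy on the connected components of its fibres.
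\end{theorem}

In rank two, the classification of Corlette--Simpson \cite{CS} and Loray--Pereira--Touzet \cite{LPT} removes the hypothesis on $\bV$:

\begin{cor}\label{rank_two}
For $U$ as above, the conclusion of theorem \ref{main_local_systems} holds, with an absolute bound on $\dim W$, for every Zariski dense representation $\pi_1(U) \to \mathrm{SL}_2(\bC)$. If the image contains a non-trivial unipotent element, one can take $\dim W \leq 6$.
\end{cor}

There is also an arithmetic consequence. The Bombieri--Lang conjecture asserts that a positive-dimensional variety of general type over a number field does not have a dense set of rational points. Proofs have recently been announced (see the introduction of \cite{GHX}); we keep it as a hypothesis.

\begin{cor}
Assume the Bombieri--Lang conjecture. Then the Zariski closure of the set of points of a Hilbert modular variety over any given number field has dimension at most $6$.
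\end{cor}

We do not know whether $7$ is optimal, and the other constants are not made explicit. We prove nothing about entire curves, for which the Green--Griffiths--Lang conjecture is known on surfaces \cite{GHX} and open in higher dimension.\\

The proof compares the boundary $\Delta$ of a log-compactification $X$ with $K_X + \Delta$. The Ax--Schanuel theorem of Bakker and Tsimerman \cite{BT19} shows that, when $\dim X$ is large, the projections to any $m$ factors of $\cD$ are independent. By a theorem of Campana and P\u{a}un \cite{CP}, $K_X + \Delta$ then dominates $m$ times the \emph{average} of the canonical bundles of the factors, plus $m$ times a boundary term given by the ages of the local monodromies, as in the Reid--Tai criterion \cite{Tai}. The main step (section \ref{poles}) shows that this average dominates a fixed multiple of the part of $\Delta$ where the age is small. To get a constant independent of the field, we glue local plurisubharmonic functions in a metric averaged over its real places. Cusps are handled by Kiselman's minimum principle \cite{Kis}. Elliptic elements are handled by Breuillard's height gap theorem \cite{Bre}, whose use as a Margulis lemma is due to Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR}.

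\subsection{Notations}
Varieties are complex, quasi-projective and irreducible. For $\bR$-divisor classes, $A \succeq B$ means that $A - B$ is pseudo-effective. We set $dd^c = \frac{i}{2\pi}\partial\bar\partial$ and denote by $\bH$ the upper half-plane. A plurisuperharmonic function is allowed to be identically $+\infty$. On a bounded symmetric domain, $\dist$ is the Kobayashi distance, normalized so that $\dist(0,z) = \operatorname{artanh}|z|$ in the unit disc. It equals the Carath\'eodory distance and is comparable to the Bergman distance.

\section{Variations of Hodge structures}

\subsection{Adjoint variations}\label{adjoint}

\begin{defn}
An \emph{adjoint variation} on a smooth variety $U$ is a $\bZ$-PVHS $\fg$ of weight zero, with a flat Lie bracket on $\fg_{\bQ}$ which is a morphism of Hodge structures, such that:
\begin{enumerate}
\item $\fg_{\bQ}$ is semi-simple and is polarized by the opposite of its Killing form;
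\item the identity component of the Zariski closure of the monodromy group $\Gamma$ is the adjoint group $\bG$ of $\fg_{\bQ}$.
\end{enumerate}
It is \emph{irreducible} if $\fg_{\bQ}$ is a non-zero irreducible local system.
\end{defn}

The Hodge grading is a derivation, hence is inner. The sub-local systems of $\fg_{\bQ}$ are the $\Gamma$-stable ideals. They are therefore subvariations, and $\fg_{\bQ}$ is a direct sum of irreducible adjoint variations.

\begin{ex}\label{monodromy_algebra}
Let $\bW$ be a $\bZ$-PVHS and $\fh \subset \End(\bW_{\bQ})$ the Lie algebra of its algebraic monodromy group. The identity component of this group is normal in the derived generic Mumford--Tate group \cite{And}, so $\fh$ is an adjoint variation. The Higgs field of $\bW$ takes its values in $\fh_{\bC}$, so the differentials of the period maps of $\bW$ and $\fh$ have the same kernel.
\end{ex}

Let $\fg$ be an irreducible adjoint variation. Since the Weil operator is an inner Cartan involution, the simple ideals of $\fg_{\bC}$ are defined over $\bR$. Grouping them into $\Gamma$-orbits gives
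\[ \fg_{\bR} = \bigoplus_{\sigma \in \Sigma} \fg_\sigma, \]
where $\Sigma$ is the set of embeddings of the totally real field $F = \End_\Gamma(\fg_{\bQ})$. We set $g = [F:\bQ]$, and we call $d = \dim_F \fg_{\bQ} = \dim_{\bR} \fg_\sigma$ the \emph{absolute dimension} of $\fg$. Thus $\Gamma \subset \mathrm{GL}_d(F)$, and we write $\gamma_\sigma$ for the action of $\gamma \in \Gamma$ on $\fg_\sigma$. Each map $\gamma \mapsto \gamma_\sigma$ is injective.

The period map is a $\Gamma$-equivariant holomorphic map from the universal cover,
\[ \varphi = (\varphi_\sigma) : \tU \longrightarrow \cD = \prod_{\sigma \in \Sigma} \cD_\sigma, \]
where $\cD$ is a $\bG(\bR)^+$-orbit of Hodge structures, open in its compact dual $\check{\cD} = \prod \check{\cD}_\sigma$. Let $S \subset \Sigma$ be the set of $\sigma$ for which $\cD_\sigma$ is not a point. For $\sigma \notin S$, the group $\Gamma$ preserves a Euclidean norm on $\fg_\sigma$. For $I \subset S$ we denote by $\varphi_I : \tU \to \cD_I = \prod_{\sigma \in I}\cD_\sigma$ the partial period map.

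\subsection{Partial period maps}
Let $\bG_1, \dots, \bG_q$ be the $\bQ$-simple factors of $\bG$. They are permuted transitively by $\Gamma$. Each $\fg_\sigma$ therefore contains a simple ideal coming from each of them, so $q \leq d/3$.

\begin{lem}\label{submersive}
Assume that $\varphi$ is generically immersive. If $\dim \cD_I \leq (\dim U)/q$, then $\varphi_I$ is generically submersive.
\end{lem}

\begin{proof}
We use the following case of the Ax--Schanuel theorem \cite[theorem 1.1]{BT19}, applied on a finite \'etale cover of $U$. Let $Y \subset \check{\cD}$ be an algebraic subvariety and $A$ an irreducible component of $\varphi^{-1}(Y)$ with $\operatorname{codim}_{\tU} A < \operatorname{codim}_{\check{\cD}} Y$. Then $\varphi(A)$ lies in an orbit $\mathbf{M}(\bR)^+ \cdot y \neq \cD$, where $\mathbf{M}$ is a normal $\bQ$-subgroup of the Mumford--Tate group of $y \in \cD$.

The components $\varphi^1, \dots, \varphi^q$ of $\varphi$ corresponding to the $\bG_i$ are permuted by $\Gamma$, so they have the same generic rank $k \geq (\dim U)/q$. Suppose that $\varphi_I$ is nowhere submersive, and let $A$ be the component of the fibre of $\varphi_I$ through a very general point $x$. Then $\operatorname{codim} A < \dim \cD_I$, and the theorem applies. The Mumford--Tate group of $\varphi(x)$ is $\bG$, and it is contained in that of $y$. Hence $\mathbf{M}$ is a proper normal subgroup of $\bG$, and some $\varphi^i$ is constant on $A$. As $\varphi^i$ has rank $k$ at $x$, we get $k \leq \operatorname{codim} A < \dim \cD_I$, a contradiction.
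\end{proof}

Until the end of section \ref{poles} we make the assumption
\begin{equation}\tag{$*$}\label{star}
\text{$\varphi$ is generically immersive and every $\varphi_\sigma$ is generically submersive.}
\end{equation}
By Griffiths transversality, $\fg$ is then of type $(1,-1)$, $(0,0)$, $(-1,1)$. For $\sigma \in S$, the space $\cD_\sigma$ is a bounded symmetric domain. The simple ideals of $\fg_\sigma$ are conjugate under $\Gamma$, so none is compact, and $\fg_\sigma^{0,0} = [\fg_\sigma^{1,-1}, \fg_\sigma^{-1,1}]$. The Killing form identifies $\cF^1\fg_\sigma$ with $\varphi_\sigma^*\Omega^1_{\cD_\sigma}$.

For a given $d$ there are finitely many possibilities for $(\fg_\sigma, \cD_\sigma)$. The letters $c$ and $C$ will denote positive constants which \emph{depend only on $d$} and may change from line to line.

\subsection{Canonical extensions and ages}\label{ages}
Let $X$ be a smooth projective compactification of $U$ whose boundary $\Delta = \sum \Delta_j$ has simple normal crossings. The local monodromy $\gamma_j$ around $\Delta_j$ is quasi-unipotent, and the variation extends across the components with $\gamma_j = 1$, cf. \cite{Sch}. Enlarging $U$, we assume that all the $\gamma_j$ are non-trivial.

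Fix $\sigma \in S$. Near a smooth point of $\Delta$ lying on $\Delta_j$, take coordinates $(t,w)$ with $\Delta_j = \{t = 0\}$, and extract a root of $t$ to make the monodromy unipotent. On this cyclic cover, the Hodge filtration extends by subbundles to the canonical extension of $\fg_\sigma$ \cite{Sch}. Choose a frame $(v_\beta)$ of the extended $\cF^1$ made of eigenvectors of the Galois group, and let $a_\beta \in [0,1)$ be such that $t^{-a_\beta}v_\beta$ is invariant. The sections $t^{-a_\beta}v_\beta$ locally generate a coherent extension $\cE_\sigma$ of $\cF^1\fg_\sigma$ to $X$, namely its saturation in one of Deligne's extensions.

\begin{defn}
The \emph{age} of $\Delta_j$ at $\sigma$ is $a_{\sigma j} = \sum_\beta a_\beta$. Its \emph{mean age} is $a_j = \frac{1}{|S|}\sum_{\sigma \in S} a_{\sigma j}$. We set
\[ L_\sigma = \det \cE_\sigma - \sum_j a_{\sigma j}\Delta_j, \qquad L = \frac1g \sum_{\sigma \in S} L_\sigma. \]
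\end{defn}

On $U$, the Chern form of the Hodge metric of $L_\sigma$ is $\omega_\sigma = \varphi_\sigma^*\, dd^c \log K_\sigma(z,z) \geq 0$, where $K_\sigma$ is the Bergman kernel of $\cD_\sigma$. The local weight $-\log\|\bigwedge v_\beta\|^2$ is $O(\log|\log|t||)$ by the norm estimates of \cite{Sch}. It thus extends as a plurisubharmonic function across the smooth points of $\Delta$, and then across the remaining set of codimension two. So the Hodge metric is a semi-positive singular metric on $L_\sigma$, and $L_\sigma \succeq 0$. We write $\omega = \frac1g\sum_{\sigma \in S} \omega_\sigma$.

\begin{lem}\label{age_lemma}
\begin{enumerate}
\item For $\sigma \in S$, every eigenvalue of $\gamma_j$ on $\fg_\sigma$ has the form $e^{2\pi i\theta}$ with $|\theta| \leq a_{\sigma j}$.
\item If $S = \Sigma$ and $\gamma_j$ is not unipotent, then $a_j \geq 1/2\pi$.
\end{enumerate}
\end{lem}

\begin{proof}
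A generator of the Galois group acts on the fibre of the canonical extension at $t=0$ with the same eigenvalues as $\gamma_j$. It preserves the bracket and the limit Hodge filtration, which is a point of $\check{\cD}_\sigma$. In the associated graded Lie algebra, the pieces of degree $1$ and $-1$ are dual and their brackets span the piece of degree $0$. So $\theta$ can be chosen among the $\pm a_\beta$ and the $a_\beta - a_{\beta'}$. This proves (1).

For (2), the product of the $1 - \zeta$, where $\zeta$ runs through the eigenvalues $\neq 1$ of $\gamma_j$ on $\fg_{\bC}$, is a non-zero integer. Each $\fg_\sigma$ contributes the same number $n \geq 1$ of factors, all of modulus at most $2\pi a_{\sigma j}$. Hence $\prod_\sigma (2\pi a_{\sigma j})^n \geq 1$, and we conclude by comparing arithmetic and geometric means.
\end{proof}

\section{Differential forms with logarithmic poles}

We use two known results. Since $\varphi$ is generically immersive, $K_X + \Delta$ is big \cite{Zuo}, \cite[theorem 1.1]{BC}. Since $K_X + \Delta$ is pseudo-effective, every torsion-free quotient of $\Omega^1_X(\log \Delta)$ has pseudo-effective determinant \cite{CP}.

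\begin{prop}\label{first_inequality}
Let $1 \leq m \leq |S|$, and assume that $\varphi_I$ is generically submersive for every $I \subset S$ with $m$ elements. Then
\[ K_X + \Delta \succeq m\Big(L + \sum_j a_j\Delta_j\Big). \]
\end{prop}

\begin{proof}
On the cyclic cover of section \ref{ages}, the Higgs field has logarithmic poles. So the codifferential of $\varphi_\sigma$ sends $v_\beta$ to a holomorphic section of the pull-back of $\Omega^1_X(\log \Delta)$. This section has the same character as $v_\beta$, hence is divisible by $t^{a_\beta}$. The codifferential therefore extends to a map $\cE_\sigma \to \Omega^1_X(\log \Delta)$.

For $|I| = m$, the map $\bigoplus_{\sigma \in I}\cE_\sigma \to \Omega^1_X(\log\Delta)$ is injective. Applying \cite{CP} to its cokernel modulo torsion, we obtain
\[ K_X + \Delta \succeq \sum_{\sigma \in I}\Big(L_\sigma + \sum_j a_{\sigma j}\Delta_j\Big). \]
It remains to average over $I$, and to note that $\frac{1}{|S|}\sum_{\sigma \in S} L_\sigma \succeq L$.
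\end{proof}

\section{Plurisubharmonic functions with poles at infinity}\label{poles}

This section is devoted to the boundary components on which proposition \ref{first_inequality} gains little.

\begin{prop}\label{second_inequality}
There are constants $\eta \in (0, 1/2\pi)$ and $c > 0$, depending only on $d$, such that
\[ L \succeq c\,\Delta_\eta, \qquad \text{where } \Delta_\eta = \sum_{a_j < \eta}\Delta_j. \]
\end{prop}

\subsection{Ends}
For each component of $\Delta_\eta$, fix coordinates $(t,w)$ as in section \ref{ages} on a neighbourhood of a closed unit polydisc. Let $B$ be the unit polydisc in the variables $w$. An \emph{end} is a lift $e : \bH \times B \to \tU$ of one of the maps $(\tau, w) \mapsto (e^{2\pi i\tau}, w)$. The group $\pi_1(U)$ permutes the ends. Each end has a monodromy $\gamma_e \in \Gamma$, with $\varphi(e(\tau+1,w)) = \gamma_e\varphi(e(\tau,w))$.

Let $u \geq 0$ be a plurisuperharmonic function on $\tU$. We say that $u$ has \emph{slope at least $s$} along $e$ if $u \circ e \geq s \im\tau$. By the minimum principle on $\bH$, it is enough that $u(e(\tau,w)) - s\im\tau$ be bounded below for each $w$. For a set $E$ of ends and $x \in \tU$, put
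\[ Y_E(x) = \inf\,\{u(x) : \text{$u$ has slope at least $1$ along every $e \in E$}\} \in [0, +\infty]. \]
This quantity is increasing in $E$, and $Y_{E \cup E'} \leq Y_E + Y_{E'}$.

For $x \in \tU$ we write $x_\sigma = \varphi_\sigma(x)$, and we use the averaged distance
\[ \rho(x,y) = \frac1g\sum_{\sigma \in S}\dist(x_\sigma, y_\sigma), \]
both on $\tU$ and on $\cD$.

\subsection{Gluing}

\begin{lem}\label{gluing}
Let $\ell_e : \tU \to \bR$ be a $\pi_1(U)$-equivariant family of functions indexed by the ends. Set
\[ E(x) = \{e : \ell_e(x) < 0\}, \qquad E'(x) = \{e : -1 \leq \ell_e(x) < 0\}. \]
Assume that, for some constants $C_1, C_2$ depending only on $d$:
\begin{enumerate}
\item[(a)] $|\ell_e(x) - \ell_e(y)| \leq C_1\rho(x,y)$ for all $e$, $x$, $y$;
\item[(b)] $\ell_e(e(\tau,w)) < -1$ for $\im\tau$ large, uniformly in $w$;
\item[(c)] $Y_{E'(x)}(x) \leq C_2$ for all $x$, and $Y_{E(x)}(x) < \infty$ for some $x$.
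\end{enumerate}
Then $L \succeq c\,\Delta_\eta$.
\end{lem}

\begin{proof}
Consider the averaged diastasis
\[ \delta(x,y) = \frac1g\sum_{\sigma \in S}\delta_\sigma(x_\sigma,y_\sigma), \qquad \delta_\sigma(z,z') = \log\frac{K_\sigma(z,z)K_\sigma(z',z')}{|K_\sigma(z,z')|^2}. \]
It is invariant and non-negative, it vanishes on the diagonal, and $dd^c\delta(\cdot,y) = \omega$. Any two points of $\cD_\sigma$ lie in a maximal polydisc, on which $\delta_\sigma$ is a positive combination of the functions $\log\cosh$ of the distances in the factors. Hence $\dist \leq C(\delta_\sigma + \sqrt{\delta_\sigma})$, and by concavity $\rho \leq C(\delta + \sqrt{\delta})$. Choose $\epsilon > 0$, depending only on $d$, such that $\delta < 2\epsilon$ implies $C_1\rho \leq 1$. Set $M = C_2/\epsilon$ and
\[ \psi(x) = \sup\,\{-Y_{E(y)}(x) - M\delta(x,y) \ : \ y \in \tU,\ \delta(x,y) < 2\epsilon\}. \]
This function is non-positive and $\pi_1(U)$-invariant. Taking $y = x$ shows that it is not identically $-\infty$.

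If $\delta(x,y) < 2\epsilon$, then $E(x) \subset E(y) \cup E'(x)$ by (a), so that
\[ Y_{E(x)}(x) \leq Y_{E(y)}(x) + C_2. \]
Consequently a term with $\delta(x,y) \geq \epsilon$ is no larger than the term $y = x$. The supremum is thus unchanged if $y$ runs through any set lying between $\{\delta(x,\cdot) < \epsilon\}$ and $\{\delta(x,\cdot) < 2\epsilon\}$. On $\cD$ the function $\delta$ is continuous, and proper in each variable. So the fixed set $\{\delta(x_0,\cdot) < 3\epsilon/2\}$ can be used for all $x$ near a given $x_0$. Near $x_0$, the function $\psi$ is therefore the supremum of a family of functions $-u - M\delta(\cdot,y)$ with $u$ plurisuperharmonic. Its upper semi-continuous regularization $\psi^*$ satisfies $M\omega + dd^c\psi^* \geq 0$ on $U$.

Let $x = e(\tau,w)$ with $\im\tau$ large. By (a) and (b), $e$ belongs to $E(y)$ whenever $\delta(x,y) < 2\epsilon$. Hence $\psi^* \leq -\im\tau = \frac{1}{4\pi}\log|t|^2$ for $t$ small.

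Multiply the Hodge metric of $ML$ by $e^{-\psi^*}$. Since $\psi^* \leq 0$, the result extends to a semi-positive singular metric on $X$. By Siu's theorem its curvature current dominates $\frac{1}{4\pi}[\Delta_\eta]$. So $4\pi M L \succeq \Delta_\eta$.
\end{proof}

We construct the functions $\ell_e$ separately in the cases $S = \Sigma$ and $S \neq \Sigma$. We denote by $\|\cdot\|_x$ the operator norm on $\End(\fg_\sigma)$ defined by the Hodge norm at $x$. The Hodge norms at $x$ and $y$ differ by a factor at most $\exp(C\dist(x_\sigma,y_\sigma))$. In particular
\begin{equation}\label{norm}
\log\|\gamma_\sigma\|_x \leq C\dist(x_\sigma,\gamma x_\sigma) \qquad (\gamma \in \Gamma).
\end{equation}

\subsection{The case without compact factors}
Assume that $S = \Sigma$, and take any $\eta < 1/2\pi$. By lemma \ref{age_lemma}, all the $\gamma_e$ are unipotent. In the next three lemmas we fix $\sigma$, and we let $N_e \in \fg_\sigma$ be the logarithm of $\gamma_{e,\sigma}$.

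\begin{lem}\label{tube}
Let $\fa \subset \fg_\sigma$ be an abelian subalgebra. For $z \in \cD_\sigma$, the set
\[ Q(z) = \{A \in \fa : \exp(-isA)z \in \cD_\sigma \text{ for } 0 \leq s \leq 1\} \]
is an open convex neighbourhood of $0$. For every linear form $\lambda$ on $\fa$, the function $u_\lambda(z) = \sup_{Q(z)}\lambda$ is non-negative and plurisuperharmonic on $\cD_\sigma$.
\end{lem}

\begin{proof}
The domain $\cD_\sigma$ is bounded and convex in an affine chart of $\check{\cD}_\sigma$. So for each $s$, the set of $(z,Z) \in \cD_\sigma \times \fa_{\bC}$ with $\exp(sZ)z \in \cD_\sigma$ is pseudoconvex. The intersection of these sets for $s \in [0,1]$ is open, hence pseudoconvex. Its fibre over $z$ is the tube $\fa - iQ(z)$, which is connected and therefore convex. Kiselman's minimum principle \cite{Kis} says that, on a pseudoconvex set fibred in connected tubes, the fibrewise infimum of a plurisubharmonic function independent of $\operatorname{Re} Z$ is plurisubharmonic. We apply it to $\lambda(\im Z)$.
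\end{proof}

\begin{lem}\label{semigroup}
Let $e$ be an end.
\begin{enumerate}
\item For each $w$ there is $y_0$ such that $\exp(-isN_e)\varphi_\sigma(e(\tau,w)) \in \cD_\sigma$ whenever $\im\tau$ is large and $0 \leq s \leq \im\tau - y_0$.
\item $\exp(isN_e)\cD_\sigma \subset \cD_\sigma$ for all $s \geq 0$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $w$. By the nilpotent orbit theorem \cite{Sch}, $\varphi_\sigma(e(\tau,w)) = \exp(\tau N_e)\Psi(t)$, where $\Psi$ is holomorphic at $t = 0$ with values in $\check{\cD}_\sigma$, and $\exp(\zeta N_e)\Psi(0) \in \cD_\sigma$ for $\im\zeta > y_0 - 1$, with $y_0 \geq 2$. In this proof the implied constants may depend on $e$ and $w$.

For $y \geq y_0$, the Schwarz lemma shows that $\exp(iyN_e)\Psi(0)$ is at distance $O(\log y)$ from a base point. It is thus the image of this point by an automorphism of $\cD_\sigma$ which is $y^{O(1)}$-bi-Lipschitz for a Riemannian metric on $\check{\cD}_\sigma$. So its Riemannian distance to the complement of $\cD_\sigma$ is at least $y^{-O(1)}$. Moreover $\exp(iyN_e)$ is $y^{O(1)}$-Lipschitz on $\check{\cD}_\sigma$. Hence there is $\kappa > 0$ such that, for $t$ small,
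\[ \exp(iyN_e)\Psi(t) \in \cD_\sigma \quad \text{for } y_0 \leq y \leq |t|^{-\kappa}. \]
This gives (1).

Now apply lemma \ref{tube} to $\fa = \bR N_e$ and $\lambda(N_e) = -1$. For $\im \tau$ large we get $u_\lambda(\varphi_\sigma(e(\tau,w))) \geq e^{2\pi\kappa\im\tau} - \im\tau$. So $u_\lambda \circ \varphi_\sigma$ has slope at least $s$ along $e$ for every $s$, and $u_\lambda = +\infty$ on the image of $\varphi_\sigma \circ e$. By \eqref{star} this image has non-empty interior. Hence $u_\lambda \equiv +\infty$, which is (2).
\end{proof}

\begin{lem}\label{one_place}
Let $E$ be a set of ends such that the $N_e$, $e \in E$, generate a nilpotent Lie algebra $\fa$. For every $z \in \cD_\sigma$ there is a plurisuperharmonic function $u_\sigma \geq 0$ on $\cD_\sigma$, with $u_\sigma(z) \leq 1$, such that $u_\sigma \circ \varphi_\sigma$ has slope at least $\dist(z,\gamma_e z)/(d+1)$ along every $e \in E$.
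\end{lem}

\begin{proof}
We first show that $\fa$ is abelian. Otherwise, choose a non-central element $A$ of the second term of its ascending central series. For some $e \in E$, the element $Z = [A,N_e]$ is non-zero and central. The elements $N_e + sZ = \mathrm{Ad}(\exp sA)N_e$, $s \in \bR$, all satisfy assertion (2) of lemma \ref{semigroup}. In the abelian algebra $\bR N_e + \bR Z$, each open convex set $Q(z')$ thus contains $0$ and the line $-N_e + \bR Z$. It then contains $\bR Z$. So $\zeta \mapsto \exp(\zeta Z)z'$ maps $\bC$ to $\cD_\sigma$ and is constant. This holds for all $z'$, and $\fg_\sigma$ has no compact ideal. Hence $Z = 0$, a contradiction.

Let $P \subset \fa^*$ be the compact convex set of linear forms which are at most $1$ on $Q(z)$. For $e \in E$, the set $Q(z)$ contains $-\bR_+N_e$, so $\lambda(N_e) \geq 0$ for all $\lambda \in P$. Put $p_e = \max_{\lambda \in P}\lambda(N_e)$. By the bipolar theorem, $sN_e \in Q(z)$ for $s < 1/p_e$. So $\zeta \mapsto \exp(\zeta N_e)z$ maps the half-plane $\im\zeta > -1/p_e$ to $\cD_\sigma$, and the Schwarz lemma gives $\dist(z,\gamma_e z) \leq p_e$.

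Let $\lambda$ be the centre of mass of $P$ in its affine span. On a convex body of dimension at most $d$, the value of a non-negative affine function at the centre of mass is at least $1/(d+1)$ times its maximum. Hence $\lambda(N_e) \geq p_e/(d+1)$ for all $e \in E$. Take $u_\sigma = u_\lambda$. We have $u_\sigma(z) \leq 1$, and lemma \ref{semigroup}(1) gives $u_\sigma(\varphi_\sigma(e(\tau,w))) \geq \lambda(N_e)(\im\tau - y_0)$ for $\im\tau$ large.
\end{proof}

\begin{proof}[Proof of proposition \ref{second_inequality} when $S = \Sigma$]
Set
\[ \ell_e(x) = \log d + \frac1g\sum_{\sigma}\log\|\gamma_{e,\sigma} - 1\|_x. \]
Condition (a) is clear. The singular values $s_1,\dots,s_d$ of $\gamma_{e,\sigma}$ are stable under inversion, and its trace is $d$. So the square of the Hilbert--Schmidt norm of $\gamma_{e,\sigma} - 1$ is $\sum s_i^2 - d = \frac12\sum(s_i - s_i^{-1})^2$. With \eqref{norm}, this gives $\|\gamma_{e,\sigma} - 1\|_x \leq Cr\exp(Cr)$, where $r = \dist(x_\sigma,\gamma_e x_\sigma)$. Writing $\rho_e(x) = \rho(\varphi(x),\gamma_e\varphi(x))$, we obtain by concavity
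\begin{equation}\label{size}
\ell_e(x) \leq C + \log\rho_e(x) + C\rho_e(x).
\end{equation}
By the Schwarz lemma $\rho_e(e(\tau,w)) \leq 1/\im\tau$, and (b) follows.

Fix $x$. The trace over $F$ of a product of $n \geq 1$ matrices $\gamma_e - 1$, with $e \in E(x)$, is an algebraic integer. The geometric mean of the absolute values of its conjugates is less than $d \cdot d^{-n} \leq 1$, so it vanishes. The non-unital algebra generated by these matrices therefore consists of nilpotent elements, and is strictly triangular in some basis. Lemma \ref{one_place} thus applies to $E(x)$ and $z = x_\sigma$, for each $\sigma$. The function $u = \frac1g\sum u_\sigma \circ \varphi_\sigma$ satisfies $u(x) \leq 1$ and has slope at least $\rho_e(x)/(d+1)$ along every $e \in E(x)$.

For $e \in E'(x)$, inequality \eqref{size} gives $\rho_e(x) \geq c$, hence $Y_{E'(x)}(x) \leq C$. Finally, $\Gamma$ acts properly on $\cD$ and the $\gamma_e$ have infinite order, so $\inf_e\rho_e(x) > 0$ and $Y_{E(x)}(x) < \infty$. This proves (c), and lemma \ref{gluing} applies.
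\end{proof}

\subsection{The case with compact factors}
Assume that $S \neq \Sigma$. Then $\Gamma$ embeds in an orthogonal group. Its elements are semi-simple, and the $\gamma_e$ have finite order. Their rotation angles may be small at all the places of $S$. The next lemma says that they are rarely small on $\Sigma$. Let $b_{e,\sigma}$ be the smallest $\theta \in (0,1)$ such that $e^{2\pi i\theta}$ is an eigenvalue of $\gamma_{e,\sigma}$.

\begin{lem}\label{roots}
We have $\frac1g\sum_{\sigma \in \Sigma}b_{e,\sigma}^{-1/3} \leq C$.
\end{lem}

\begin{proof}
The characteristic polynomial of $\gamma_e$ on $\fg_{\bQ}$ is a product of cyclotomic polynomials, of total degree $dg$. So it suffices to bound, independently of $n \geq 2$, the mean of $(j/n)^{-1/3}$ over the integers $0 < j < n$ prime to $n$. The proportion of them with $j/n \leq \theta$ is zero if $\theta < 1/n$. Otherwise, by inclusion-exclusion, it is at most $\theta + 2^{\nu}/\phi(n)$, where $\nu$ is the number of primes dividing $n$ and $\phi$ is Euler's function. This is $\theta + O(n^{-1/2}) = O(\theta^{1/2})$, and the bound follows because $1/2 > 1/3$.
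\end{proof}

Let $\Fix_\sigma(\gamma) \subset \cD_\sigma$ be the fixed locus of $\gamma$, and put
\[ R_e(x) = \frac1g\sum_{\sigma \in S}\dist(x_\sigma, \Fix_\sigma(\gamma_e)). \]

\begin{lem}\label{commute}
There are $\epsilon_0 > 0$ and $\eta \in (0,1/2\pi)$, depending only on $d$, with the following property. If $e$ and $e'$ are ends of $\Delta_\eta$ with $R_e(x) < \epsilon_0$ and $R_{e'}(x) < \epsilon_0$ for some $x$, then $\gamma_e$ and $\gamma_{e'}$ commute.
\end{lem}

\begin{proof}
The normalized height of a finite set $T \subset \mathrm{GL}_d(F)$ is $\frac1g\sum_v n_v\log^+ r_v(T)$, where $v$ runs through the places of $F$, $n_v$ is the local degree and $r_v$ the joint spectral radius. By the height gap theorem \cite{Bre}, if this height is smaller than a positive constant depending only on $d$, then $T$ generates a virtually solvable group.

Take $T = \{\gamma_e,\gamma_{e'}\}$. The group $\Gamma$ is bounded at the finite places and at the places outside $S$. By \eqref{norm}, the height of $T$ is at most $C(R_e(x) + R_{e'}(x))$. So for $\epsilon_0$ small, $T$ generates a virtually solvable group. By the theorems of Jordan and Mal'cev \cite[3.6 and 10.11]{Weh}, this group has a triangularizable subgroup of index bounded in terms of $d$. That subgroup is abelian, as $\Gamma$ has no non-trivial unipotent element. Hence $\gamma_e^J$ and $\gamma_{e'}^J$ commute, for an integer $J \geq 1$ depending only on $d$.

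Take $\eta = 1/(7J)$. For each of the two ends, the age is at least $3\eta$ at fewer than one third of the places of $S$. So there is $\sigma \in S$ at which both ages are less than $3\eta$. By lemma \ref{age_lemma}(1), distinct eigenvalues of $\gamma_{e,\sigma}$ have distinct $J$-th powers, and $\gamma_{e,\sigma}$ is a polynomial in $\gamma_{e,\sigma}^J$. The same holds for $e'$. Thus $\gamma_{e,\sigma}$ and $\gamma_{e',\sigma}$ commute, and so do $\gamma_e$ and $\gamma_{e'}$.
\end{proof}

\begin{proof}[Proof of proposition \ref{second_inequality} when $S \neq \Sigma$]
Take $\epsilon_0$ and $\eta$ as in lemma \ref{commute}, and set $\ell_e = 2(R_e - \epsilon_0)/\epsilon_0$. Condition (a) is clear.

In Harish-Chandra coordinates centred at a fixed point, $\gamma_e$ acts linearly on $\cD_\sigma$, and we may assume that it is diagonal. The map $\varphi_\sigma \circ e$ extends holomorphically, with values in $\cD_\sigma$, as a function of $w$ and of a root of $t$. A coordinate with eigenvalue $e^{2\pi i\theta}$, $0 < \theta < 1$, pulls back to $t^\theta$ times a holomorphic function. Hence
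\begin{equation}\label{approach}
\dist\big(\varphi_\sigma(e(\tau,w)), \Fix_\sigma(\gamma_e)\big) = O(|t|^{b_{e,\sigma}}),
\end{equation}
which gives (b).

Fix $x$. The $\gamma_e$, $e \in E(x)$, commute and are simultaneously diagonalizable. So there are at most $2^d$ possibilities for the subspace $\ker(\gamma_e - 1)$, and we divide $E(x)$ into classes accordingly. A point of $\cD_\sigma$ is fixed by $\gamma_e$ if and only if the element of $\fg_\sigma \otimes \bC$ defining its Hodge grading is. Thus all the ends of a class have the same fixed loci $\Phi_\sigma$.

Consider one class, and put $r_\sigma = \dist(x_\sigma,\Phi_\sigma)$ for $\sigma \in S$. If $r_\sigma = 0$, set $u_\sigma = 0$. Otherwise pick an end $e_0$ in the class. The circumcentre, for the Bergman metric, of the orbit of $x_\sigma$ under $\gamma_{e_0}$ lies in $\Phi_\sigma$. So some power $h$ of $\gamma_{e_0}$ satisfies $\kappa := \dist(x_\sigma,hx_\sigma) \geq c\,r_\sigma$. Choose a holomorphic map $f_0$ from $\cD_\sigma$ to the unit disc with $f_0(x_\sigma) = -f_0(hx_\sigma) = \tanh(\kappa/2)$, and set
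\[ f = \tfrac12(f_0 - f_0 \circ h), \qquad u_\sigma = -\sinh\kappa \cdot \log|f|. \]
The function $u_\sigma$ is non-negative and plurisuperharmonic, and
\[ u_\sigma(x_\sigma) = \sinh\kappa \cdot \operatorname{arsinh}(1/\sinh\kappa) \leq 1. \]
Since $f$ vanishes on $\Phi_\sigma$, estimate \eqref{approach} shows that $u_\sigma \circ \varphi_\sigma$ has slope at least $2\pi b_{e,\sigma}\sinh\kappa \geq c\,b_{e,\sigma}r_\sigma^4$ along \emph{every} end $e$ of the class. By H\"older's inequality and lemma \ref{roots},
\[ R_e(x)^4 \leq \Big(\frac1g\sum_{\sigma \in S} b_{e,\sigma}r_\sigma^4\Big)\Big(\frac1g\sum_{\sigma \in S} b_{e,\sigma}^{-1/3}\Big)^3 \leq \frac{C}{g}\sum_{\sigma \in S} b_{e,\sigma}r_\sigma^4. \]

Summing the functions $\frac1g\sum u_\sigma \circ \varphi_\sigma$ over the classes, we get a function $u$ with $u(x) \leq 2^d$ and slope at least $c\,R_e(x)^4$ along every $e \in E(x)$. For $e \in E'(x)$ we have $R_e(x) \geq \epsilon_0/2$, so $Y_{E'(x)}(x) \leq C$. If $x$ is very general, then by \eqref{star} the finitely many values $R_e(x)$, $e \in E(x)$, are positive, so $Y_{E(x)}(x) < \infty$. This proves (c), and lemma \ref{gluing} applies.
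\end{proof}

\section{Proof of the main theorem}

\begin{theorem}\label{precise}
For every $d$ there is an integer $N(d)$ with the following property. Let $U$ be a smooth variety carrying an irreducible adjoint variation of absolute dimension $d$ whose period map is generically immersive. If $\dim U \geq N(d)$, then $U$ is of general type.
\end{theorem}

\begin{proof}
Let $\eta$ and $c$ be the constants of proposition \ref{second_inequality}. Choose an integer $m$ with $m\eta \geq 2$ and $mc \geq 2$, and set $N(d) = md^2$.

Suppose that $\dim U \geq N(d)$. Since $\dim\cD_\sigma \leq d$ and $\dim U \leq \dim\cD$, we have $|S| \geq m$. By lemma \ref{submersive}, $\varphi_I$ is generically submersive whenever $|I| \leq m$. In particular \eqref{star} holds. Propositions \ref{first_inequality} and \ref{second_inequality} give
\[ K_X + \Delta \succeq mc\,\Delta_\eta + m\eta\,(\Delta - \Delta_\eta) \succeq 2\Delta. \]
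So $2K_X = (K_X + \Delta) + (K_X - \Delta)$ is the sum of a big class and a pseudo-effective class, and is big.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
The lattice $\Gamma$ is an arithmetic subgroup of $\bG(\bQ)$, where $\bG$ is the restriction of scalars of an absolutely simple adjoint group of dimension $d = \dim\Aut(\Omega)$ over a totally real field. The Lie algebra of $\bG$ defines a $\bZ$-PVHS on the quotient of the open subset of $\cD$ where $\Gamma$ acts freely. The complement of this quotient is a union of proper special subvarieties. So a Hodge generic subvariety $Z$ of positive dimension has a smooth dense open subset carrying this variation, with immersive period map. The connected algebraic monodromy group is a non-trivial normal $\bQ$-subgroup of $\bG$ \cite{And}, hence equals $\bG$. We thus have an irreducible adjoint variation of absolute dimension $d$, and we can take $N = N(d)$.
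\end{proof}

\section{The case of Hilbert modular varieties}\label{Hilbert}

When the $\cD_\sigma$ are half-planes and $S = \Sigma$, the horoballs are disjoint and no gluing is needed. The constant $1/2\pi$ below is the one found by Bakker and Tsimerman \cite{BT18} for toroidal compactifications of Hilbert modular varieties, and we follow their use of horoballs.

\begin{theorem}\label{seven}
In theorem \ref{precise}, assume that $\fg_\sigma \simeq \mathfrak{sl}_2(\bR)$ for all $\sigma \in \Sigma$. If $\dim U \geq 7$, then $U$ is of general type.
\end{theorem}

\begin{proof}
Here $S = \Sigma$, $\cD = \bH^g$ and $q = 1$. Let $k = \dim U$. By lemma \ref{submersive}, \eqref{star} holds and proposition \ref{first_inequality} applies with $m = k$. Let $\Delta_u$ be the sum of the components of $\Delta$ with unipotent monodromy. We claim that $L \succeq \frac{1}{2\pi}\Delta_u$. Granting this, lemma \ref{age_lemma}(2) gives
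\[ K_X + \Delta \succeq \frac{k}{2\pi}\Delta. \]
As $k > 2\pi$, we get $K_X - \alpha\Delta \succeq 0$ for some $\alpha > 0$. So $(1+\alpha)K_X = \alpha(K_X + \Delta) + (K_X - \alpha\Delta)$ is big.

Let us prove the claim. Given a unipotent element $\gamma \neq 1$ of $\Gamma$, choose coordinates on $\bH^g$ in which $\gamma$ is a translation $z_\sigma \mapsto z_\sigma + b_\sigma$, and set
\[ H_\gamma(z) = \prod_\sigma\big(\im z_\sigma/|b_\sigma|\big)^{1/g}. \]
Suppose that $\gamma'$ is unipotent and does not commute with $\gamma$. We can choose the coordinates so that $\gamma'$ is $z_\sigma \mapsto z_\sigma/(b'_\sigma z_\sigma + 1)$. Then
\[ H_\gamma H_{\gamma'} = \prod_\sigma\Big(\frac{(\im z_\sigma)^2}{|z_\sigma|^2\,|b_\sigma b'_\sigma|}\Big)^{1/g} \leq \prod_\sigma|b_\sigma b'_\sigma|^{-1/g}. \]
The Killing form takes the value $4b_\sigma b'_\sigma$ on $(\log\gamma_\sigma,\log\gamma'_\sigma)$, so the $b_\sigma b'_\sigma$ are the conjugates of a non-zero element of $F$. This element is an algebraic integer, because the trace of $\gamma\gamma'$ on $\fg_\sigma$ is $(2 + b_\sigma b'_\sigma)^2 - 1$. Hence $H_\gamma H_{\gamma'} \leq 1$.

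Call \emph{cusp} a maximal set $\fc$ of commuting non-trivial unipotent elements of $\Gamma$. The functions $H_\gamma$, $\gamma \in \fc$, are proportional. Let $H_{\fc}$ be their supremum. It is finite, since by Zariski density $\fc$ has a conjugate different from itself. The horoballs $\{H_{\fc} > 1\}$ are pairwise disjoint. They form a locally finite family, because those meeting a given compact set contain disjoint balls of fixed radius at bounded distance from it.

Define $\psi = 2(\log H_{\fc} - H_{\fc} + 1)$ on $\{H_{\fc} > 1\}$, and $\psi = 0$ outside the horoballs. This function is $\Gamma$-invariant, non-positive and of class $C^{1,1}$. The form $\omega$ is the pull-back of $-2\,dd^c\log H_{\fc}$. So on a horoball we have
\[ \omega + dd^c\psi = -2\,dd^cH_{\fc} \geq 0, \]
as $H_{\fc}$ is a concave function of the $\im z_\sigma$. Thus $\psi$ induces a function on $U$ with $\omega + dd^c\psi \geq 0$. Near a component of $\Delta_u$ with monodromy $\gamma$, the Schwarz lemma gives $H_\gamma \circ \varphi \geq \im\tau$, where $t = e^{2\pi i\tau}$. Hence $\psi \leq (\frac{1}{2\pi} - o(1))\log|t|^2$, and the claim follows as at the end of the proof of lemma \ref{gluing}.
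\end{proof}

\begin{proof}[Proof of theorem \ref{main_Hilbert}]
Let $Z$ be a subvariety of dimension at least $7$. The elliptic points of $\Gamma \backslash \bH^g$ are isolated. So a smooth dense open subset of $Z$ carries the $\bZ$-PVHS defined by $\mathfrak{sl}_2(F)$, with immersive period map. Let $\fh \subset \mathfrak{sl}_2(F)$ be its monodromy Lie algebra. By example \ref{monodromy_algebra}, it is a non-zero adjoint variation with immersive period map.

The projections of $\fh_{\bR}$ to the $g$ factors $\mathfrak{sl}_2(\bR)$ are Galois conjugate. So they are all non-zero, and they are surjective because $\fh$ is semi-simple. Each projection is therefore non-zero on exactly one simple ideal of $\fh_{\bR}$, and every simple ideal arises in this way. It follows that these ideals are isomorphic to $\mathfrak{sl}_2(\bR)$, stable under the monodromy, and permuted transitively by $\Aut(\bC)$. So $\fh$ is irreducible, and theorem \ref{seven} applies.
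\end{proof}

\section{Local systems of bounded rank}

\begin{lem}\label{descent}
Let $\fg$ be an irreducible adjoint variation on $U$. After shrinking $U$, it is the pull-back by a dominant morphism $U \to Y$ of an adjoint variation with the same monodromy group and with generically immersive period map.
\end{lem}

\begin{proof}
Let $\Lambda$ be the group of Lie algebra automorphisms of $\fg_{\bQ}$ which preserve the lattice and $\cD$. By \cite{BBT}, the closure $Y_0$ of the image of $U$ in $\Lambda \backslash \cD$ is algebraic, and so is $U \to Y_0$.

The set $\varphi(\tU)$ is $\Gamma$-stable, hence Zariski dense in $\check{\cD}$. An element of $\Lambda$ which fixes it pointwise thus acts trivially on $\check{\cD}$, and so on the non-compact simple ideals of $\fg_{\bR}$. Every $\bQ$-simple ideal contains one of these, because $\Gamma$ is discrete and its Zariski closure contains $\bG$. Being rational, the element is trivial. So a smooth dense open subset of $Y_0$ avoids the orbifold locus, and the variation descends to it.

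Let $Y$ be the normalization of this open set in the function field of $U$. After shrinking, $Y$ is smooth and $U \to Y$ is a topological fibration with connected fibres. Then $\pi_1(U) \to \pi_1(Y)$ is surjective, so the two monodromy groups agree.
\end{proof}

\begin{proof}[Proof of theorem \ref{main_local_systems}]
Let $\bW$ be a $\bZ$-PVHS such that $\bV$ is a direct summand of $\bW_{\bC}$. The local system $\bW_{\bQ}$ is semi-simple and its isotypic components are subvariations. Discarding some of them, we may assume that every irreducible constituent of $\bW_{\bC}$ is Galois conjugate to a constituent of $\bV$.

Decompose the monodromy Lie algebra of $\bW$ as a sum $\fh = \bigoplus\fg^{(i)}$ of irreducible adjoint variations, of absolute dimensions $d_i$. Each $\fg^{(i)}$ is defined over $\bQ$ and acts non-trivially on $\bW$, so it acts non-trivially on $\bV$. The kernel of $\fh_{\bC} \to \End(\bV)$ is an ideal stable under the monodromy. Hence, for each $i$, one of the summands $\fg^{(i)}_\sigma \otimes \bC$ meets this kernel trivially, and $\sum d_i \leq r^2$.

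Let $U \to Y_i$ be given by lemma \ref{descent} for $\fg^{(i)}$. The variety $Y_i$ has positive dimension, so by hypothesis it is not of general type. By theorem \ref{precise}, $\dim Y_i < N(d_i)$. Take $W = \prod Y_i$, whose dimension is bounded in terms of $r$. Along a fibre of $U \to W$, the monodromy of $\bW$ centralizes $\fh$. The centralizer of $\fh$ in the algebraic monodromy group is finite, since $\fh$ is semi-simple.
\end{proof}

\begin{proof}[Proof of corollary \ref{rank_two}]
By \cite{CS, LPT}, the induced representation in $\mathrm{PSL}_2(\bC)$ either factors through an orbicurve, or is the pull-back of a tautological representation by a morphism to a polydisc Shimura orbifold. In the first case we take for $W$ the curve. In the second case the adjoint local system $\bV$, of rank $3$, is of Hodge origin. In the preceding proof, the image of $\fh_{\bC}$ in $\End(\bV)$ is then $\mathfrak{sl}_2(\bC)$. So $\fh$ is irreducible of absolute dimension $3$, and $\dim W < N(3)$. If the monodromy group contains a non-trivial unipotent element, then $\fh_{\bR}$ has no compact ideal, and theorem \ref{seven} gives $\dim W \leq 6$.
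\end{proof}

\begin{rem}
Let $U$ be a variety of dimension $k$ with a variation as in theorem \ref{precise}, and let $U \dashrightarrow \bP^k$ be a dominant map of degree $n$. Applying theorem \ref{main_local_systems} to the direct image of $\fg_\sigma \otimes \bC$ on an open subset of $\bP^k$, we get $k \leq M(nd)$. So the degree of irrationality of the subvarieties in theorems \ref{main} and \ref{main_Hilbert} tends to infinity with their dimension, uniformly in the lattice and in the field.
\end{rem}

\end{document}
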